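\documentclass[10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\QQ{\mathbf Q}\def\ZZ{\mathbf Z}\def\FF{\mathbf F}\def\TT{\mathbf T}
\def\Qbar{\QQ^{\mathrm{ac}}}\def\cO{\mathcal O}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cT{\mathcal T}\def\cA{\mathcal A}
\def\cH{\mathcal H}\def\cS{\mathcal S}\def\bH{\mathbf H}\def\bS{\mathbf S}
\def\rH{\mathrm H}\def\rG{\mathrm G}\def\rM{\mathrm M}\def\rT{\mathrm T}
\def\rU{\mathrm U}\def\rt{\mathrm t}\def\tq{\mathsf q}
\def\fm{\mathfrak m}\def\fq{\mathfrak q}\def\fP{\mathfrak P}\def\fg{\mathfrak g}
\def\GL{\mathrm{GL}}\def\Gal{\mathrm{Gal}}\def\Hom{\mathrm{Hom}}
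\def\End{\mathrm{End}}\def\Frob{\mathrm{Frob}}\def\HT{\mathrm{HT}}
\def\loc{\mathrm{loc}}\def\Sel{\mathrm{Sel}}\def\Sha{\mathrm{Sha}}
\def\ad{\mathrm{ad}}\def\tr{\mathrm{tr}}\def\cyc{\chi_{\mathrm{cyc}}}

\begin{document}

\title[Diagonal classes and Tate--Shafarevich groups]
{Diagonal classes in weight one, Taylor--Wiles primes and the finiteness of
Tate--Shafarevich groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\QQ$ be an elliptic curve without complex multiplication and let $\rho$ be a
tensor product of two odd two-dimensional Artin representations with inverse
determinants. Under a condition on local signs, we prove that $L(E,\rho,1)\neq0$
implies the finiteness of the $\rho$-part of the Tate--Shafarevich group of $E$, apart
from its primary components at the finitely many primes where one of the two factors is
locally irreducible. No condition is placed on the reduction of $E$. The proof combines
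a reciprocity law for diagonal classes in weight one with a deformation of these classes
at Taylor--Wiles primes. As an application we obtain an analogue of Kolyvagin's rank zero
theorem for ring class characters of real quadratic fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Kolyvagin proved that an elliptic curve $E/\QQ$ with $L(E,1)\ne0$ has finite
Mordell--Weil and Tate--Shafarevich groups. The Birch and Swinnerton-Dyer conjecture
predicts the same for the $\rho$-parts of these groups, for any Artin representation
$\rho$ with $L(E,\rho,1)\neq0$. Kato \cite{Ka} proved this for Dirichlet characters. The
level raising method of Bertolini--Darmon \cite{BD} applies to ring class characters of
imaginary quadratic fields. For odd $\rho$ of dimension two, the Mordell--Weil group is
treated in \cite{BDR}, and the $p$-part of the Tate--Shafarevich group is treated in
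\cite{KLZ} for suitable ordinary $p$. All these bounds for Tate--Shafarevich groups come
from Euler systems.

When $\rho$ is a tensor product of two odd two-dimensional representations, the motive is
a triple product, and the natural source of cohomology classes is the
Gross--Kudla--Schoen diagonal cycle. These classes are not known to give an Euler system
in general. Wang \cite{Wang} studies their behaviour under level raising in weight
$(2,2,2)$ and points out an obstruction: the finite and singular parts of the local
cohomology at a level raising prime have rank three. For this reason his bound for Selmer
groups concerns only the symmetric cube. The Euler system of \cite{ACR} requires a factor
with complex multiplication. In weight $(2,1,1)$, Darmon--Rotger \cite{DR} used $p$-adic
limits of diagonal cycles to prove that $L(E,\rho,1)\ne0$ forces the $\rho$-part of the
Mordell--Weil group to be finite. Their argument bounds the image of the Selmer group in
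the local cohomology at $p$. This is enough for rational points, but it leaves the
Tate--Shafarevich group open.

In this article we bound the Tate--Shafarevich group in weight $(2,1,1)$. We avoid the
obstruction above by using primes at which the local cohomology of the triple product is
zero. The results of \cite{Wang} are not used.

\subsection{Main results}
Let $\rho_1,\rho_2$ be odd irreducible two-dimensional Artin representations of
$\rG_\QQ$, and put $\rho=\rho_1\otimes\rho_2$. Let $H/\QQ$ be a finite Galois extension
through which they factor. Choose a Galois stable lattice $\mathcal W$ in $\rho$ over the
integers of a large enough number field. For a $\Gal(H/\QQ)$-module $X$ we put
$X^\rho=(X\otimes_\ZZ\mathcal W)^{\Gal(H/\QQ)}$.

\begin{ass}\label{ass}
The curve $E$ has no complex multiplication, $\det\rho_1\cdot\det\rho_2=1$, and the local
root number $\epsilon_v(E\otimes\rho)$ is $+1$ at every prime $v$.
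\end{ass}

By \cite{Pr}, the condition at $v$ holds if $E$ has good reduction at $v$, or if one of
the $\rho_i$ is reducible on $\rG_{\QQ_v}$. In particular it holds everywhere if the
conductor of $E$ is prime to those of the $\rho_i$.

\begin{thm}\label{main}
Suppose that Assumption \ref{ass} holds and that $L(E,\rho,1)\neq0$.
\begin{enumerate}
\item Let $p$ be any prime such that $\rho_1$ and $\rho_2$ are reducible on
$\rG_{\QQ_p}$. Then the Bloch--Kato Selmer group $\rH^1_f(\QQ,V_pE\otimes\rho)$ is zero,
and $\Sha(E/H)^\rho[p^\infty]$ is finite.
\item For all but finitely many primes $p$, we have $\Sel_p(E/H)^\rho=0$.
\end{enumerate}
In particular, if $\rho_1$ and $\rho_2$ are locally reducible at every prime, then
$\Sha(E/H)^\rho$ is finite.
\end{thm}

The hypothesis in (1) holds whenever $p^2$ divides neither of the conductors of $\rho_1$
and $\rho_2$. Thus the whole group $\Sha(E/H)^\rho$ is finite when these conductors are
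square-free. The theorem covers $p=2$, primes of supersingular or additive reduction, and
primes at which $\rho_i(\Frob_p)$ is scalar. We do not treat the finitely many primes at
which some $\rho_i$ is locally irreducible, and we do not compute the order of
$\Sha(E/H)^\rho$.

The diagonal class $\kappa\in\rH^1(\QQ,T_pE\otimes\rho)$ that we use is a version of the
classes of \cite{DR,BSV}. The proof has three steps.

First, we write $\kappa$ as a cup product of two classes attached to weight one forms and
compute its dual exponential on the Tate curve (Theorem \ref{recip}). This is modelled on
Kato's reciprocity law for Siegel units \cite{Ka}, as presented in \cite{Cz}. Unlike the
reciprocity laws of \cite{DR,BSV}, it does not put $E$ in a Hida family.

Second, a Taylor--Wiles prime $q$ gives a first order deformation $c_q$ of $T_pE$ modulo
$p^n$, and we show that $c_q\cup\kappa=0$. Such ramified adjoint classes go back to Wiles;
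see \cite{KP}. They are closely related to derived Hecke operators \cite{Ve}.

Third, let $\sigma$ be a locally trivial class. The relation $c_q\cup\kappa=0$ determines
the value at $\Frob_q$ of a primitive of $\kappa\cup\sigma$. Changing $\Frob_q$ by a
commutator shows that $\sigma$ is proportional to $\kappa$ (Theorem \ref{strict}). The
evaluation of such a primitive at a limit of Frobenius elements appears, for deformations
by tame characters, in OpenAI's work on the $p$-converse theorem; see
\cite[\S1.2.2]{BT}.

\subsection{Real quadratic fields}
Let $K$ be a real quadratic field. Let $\chi$ be a ring class character of $K$ of
conductor $c$, in the narrow sense, and let $H_c$ be the narrow ring class field. We write
$X^\chi$ for $X^{\mathrm{Ind}\chi}$. The finiteness of $E(H_c)^\chi$ in analytic rank zero
is obtained in \cite{DR} under a non-vanishing hypothesis. The vanishing of Selmer groups
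is deduced in \cite{LRV} from the conjectural rationality of Darmon points. The following
result needs neither.

\begin{thm}\label{real}
Suppose that $E$ has no complex multiplication, that every prime of bad reduction of $E$
splits in $K$, and that $L(E/K,\chi,1)\ne0$. Then $E(H_c)^\chi$ is finite. The group
$\Sha(E/H_c)^\chi[p^\infty]$ is zero for almost all $p$, and it is finite for every $p$
that splits in $K$ or does not divide $c$. In particular $\Sha(E/H_c)^\chi$ is finite if
every prime factor of $c$ splits in $K$, for example if $\chi$ is a character of the
narrow class group.
\end{thm}

\subsection{Notations and conventions}
We fix a prime of the coefficient field above $p$. The completion is $L\subset
C=\mathbf C_p$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\FF$.
Let $W_i$ be a stable $\cO$-lattice in $\rho_i$. Put $W=W_1\otimes W_2$,
$T=T_pE\otimes\cO$, $V=T\otimes L$ and $\bar T=T/\varpi$. The determinants give a perfect
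pairing on $W$.

Frobenius elements are arithmetic, and $\cyc$ has Hodge--Tate weight one. For a set of
places $\Sigma$, the Galois group of the maximal extension of $\QQ$ unramified outside
$\Sigma$ is $\rG_\Sigma$. We write $\vee$ for the linear dual of a free module and for the
Pontryagin dual of a module of finite length. For a curve $Y/\QQ$ we put
$\rM(Y)=\rH^1(Y\otimes\Qbar,\cO(1))$. The Hodge--Tate map $\HT$ from $\rM(Y)$ to
differentials over $C$ is normalized to send the Kummer class of a unit to its logarithmic
derivative. The universal elliptic curve is $\cE$, the Hodge bundle is $\omega$, and the
Tate parameter is $\tq$. We identify $\Omega^1$ with $\omega^2$ so that $d\tq/\tq$
corresponds to $\omega_{\mathrm{can}}^2$. The $\rho_i$ come from weight one newforms by
\cite{KW}.

\section{Review of Hida theory and classes of weight one}
\subsection{The ordinary Tate module}
Fix $N_0\ge5$ prime to $p$ and $s\geq1$, with $s\ge2$ if $p=2$. For $r\ge s$ let
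$Y_r\subset X_r$ be the modular curves classifying $(\cE,P)$ with $P$ of order $N_0p^r$.
The transition maps are $P\mapsto pP$. The map
\[
\mathrm{AL}:(\cE,P)\mapsto(\cE/P,\ \mu_{N_0p^r}\hookrightarrow\cE/P)
\]
identifies $X_r$ with the model over $\QQ$ in which the cusp $\infty$ is rational. That
cusp corresponds to the \emph{standard cusp} $(\mathrm{Tate}(\tq),\tq_r)$, where
$\tq_r=\tq^{1/N_0p^r}$. In this section, Fourier expansions and Hecke operators are
transported through $\mathrm{AL}$. Put $\Gamma_r=1+p^r\ZZ_p$, $\Gamma=\Gamma_s$ and
$\Lambda=\cO[[\Gamma]]$. The trace from $X_{r+1}$ to $X_r$ acts on differentials as
$\rU_p\sum_{b\in\Gamma_r/\Gamma_{r+1}}\langle b\rangle$.

Let $\bH_r$ be the ordinary part of $\rM(X_r)$. Let $\bS_r$ be the module of ordinary cusp
forms of weight two with Fourier coefficients in $\cO$, and let $\TT_r=\bS_r^\vee$ be its
Hecke algebra. Write $\bH,\bS,\TT$ for the inverse limits. The rule
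\begin{equation}\label{adic}
(\omega_r)\mapsto\lim_r\sum_{b\in\Gamma/\Gamma_r}[b]^{-1}\langle b\rangle\rU_p^{r-s}\omega_r
\end{equation}
identifies $\bS$ with the module of $\Lambda$-adic forms. These are the power series over
$\Lambda$ whose specialization at each character of finite order is an ordinary cusp form
of weight two with that character.

\begin{proposition}\label{ohta}
There is an exact sequence of finitely generated $\Lambda$-modules
\[
0\to\TT\to\bH\xrightarrow{h}\bS\to0,
\]
compatible with the action of $\TT$. The map $h$ is $\rG_{\QQ_p}$-equivariant for the
unramified action on $\bS$ in which $\Frob_p$ acts by $\rU_p$. At each finite level
$\HT=\Omega_p h$, for a unit $\Omega_p$ of $\TT\widehat\otimes\breve\ZZ_p$. The algebra
$\TT$ acts faithfully on $\bS$.
\end{proposition}

\begin{proof}
For $p\geq5$ this is due to Ohta \cite{Oh}. We include a proof because we need the small
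primes. We may take $\cO=\ZZ_p$.

By \cite[Theorem 2]{Wi}, $\bH_r$ has a saturated $\rG_{\QQ_p}$-stable submodule $\bH_r^+$
of half the rank and of Hodge--Tate weight one. The quotient $\bH_r^-$ is unramified, with
$\Frob_p=\rU_p$. So $\HT$ maps $\bH^-_r$ to $\bS_r\otimes\breve\QQ_p$. By \cite{Co},
$\HT(x)$ is a limit of logarithmic derivatives of Kummer functions. Hence its expansion is
integral. Its reduction on the Igusa component $I$ through the standard cusp is $d\log$ of
the reduction of a Kummer function for $x$ modulo $p$.

We claim that these reductions span $\bS_r\otimes\FF_p^{\mathrm{ac}}$. On this space
$\rU_p$ is the Cartier operator and is bijective. So the space is spanned by logarithmic
differentials $d\phi/\phi$ on $I$. Each of them is the reduction of a holomorphic
differential on $X_{r,C}$. Choose a semistable model in which $I$ is a smooth component.
The residue theorem shows that the orders of $\phi$ at the nodes of $I$ extend to a
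$1$-cycle with coefficients in $\FF_p$ on the dual graph. The $p$-torsion of the Jacobian
surjects onto the group of such cycles. After dividing $\phi$ by a reduced Kummer
function, we may therefore assume $\mathrm{div}\,\phi=pD$. The $p$-torsion class $[D]$
lifts to the Jacobian of $X_{r,C}$, because multiplication by $p$ on the semi-abelian
scheme $\mathrm{Pic}^0$ is flat and surjective. Applying the ordinary projector proves the
claim.

Thus $\HT:\bH_r^-\otimes\breve\ZZ_p\cong\bS_r\otimes\breve\ZZ_p$. Choose a unit $\Omega_p$
with $\Frob_p\Omega_p=\rU_p\Omega_p$. Then $h=\Omega_p^{-1}\HT$ descends to $\ZZ_p$.

The Weil pairing twisted by the Atkin--Lehner involution makes $\TT_r$ self-adjoint, and
$\ker\HT$ is isotropic. Hence $\bH_r^+\cong\bS_r^\vee=\TT_r$. The transition maps on
$\bH_r^+$ are dual to the saturated inclusions $\bS_r\subset\bS_{r+1}$, so they are
surjective. Passing to the limit gives the exact sequence.

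The group $\Gamma_1(N_0p^r)$ is generated by $\Gamma_1(N_0p^{r+1})$ and its parabolic
elements. So $\bH\to\bH_r$ and $\bS\to\bS_r$ are surjective, which gives faithfulness.
Finally, $\bH$ embeds in the analogous limit for the open curves. The
$\Gamma$-coinvariants of that limit are the ordinary part of $\rM(Y_s)$, by Hida's usual
argument with $\rU_p$. This gives finite generation.
\end{proof}

\subsection{Weight one}
Let $\fP\subset\Lambda$ be the kernel of $[b]\mapsto b^{-1}$. Let $R=L$; if $p\ge5$ and
$s=1$ we also allow $R=\cO$. Tensoring with $R$ over $\Lambda/\fP=\cO$ gives an exact
sequence of free $R$-modules
\[
0\to\cA\to\cH\xrightarrow{h}\cS\to0,\qquad \cA=\TT/\fP\otimes R,\quad \cS=\cA^\vee .
\]
For $R=\cO$, freeness and duality are Hida's theorems \cite{Hi}. For $R=L$, note that a
generator of $\fP$ vanishes at no character of finite order. So $\bS/\fP$ embeds into
power series, and $\TT_\fP$ is the dual of $\bS_\fP$. The module $\cS$ contains every
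classical ordinary cusp form of weight one and level $N_0p^s$ with coefficients in $R$. As
in \cite{Wi}, one multiplies the form by the $\Lambda$-adic Eisenstein series that is
constant in weight zero, and takes the ordinary projection.

Let $\varrho$ be an odd irreducible two-dimensional Artin representation over $R$, of
conductor dividing $N_0p^s$. If $R=\cO$, assume that its image has order prime to $p$. Let
$\lambda\in\varrho^\vee$ be invariant under inertia at $p$, with
$\lambda\circ\Frob_p=\alpha\lambda$ and $\lambda\neq0$. Let $g_\alpha$ be a normalized
eigenform of weight one and level $N_0p^s$ attached to $\varrho$, with
$\rU_pg_\alpha=\alpha g_\alpha$.

\begin{proposition}\label{wt1}
There is a $\rG_\QQ$-equivariant map $j$ from $\varrho$ to the eigenspace of $g_\alpha$ in
$\cH$ such that $h(j(x))=\lambda(x)g_\alpha$.
\end{proposition}

\begin{proof}
Let $\fq\subset\cA$ be the prime defined by $g_\alpha$. By the Eichler--Shimura relation
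and \cite{BLR}, we have $\cH[\fq]=\varrho\otimes M$, and the torsion-free quotient of
$\cH/\fq\cH$ is $\varrho\otimes M'$. Here $M$ and $M'$ are free $R$-modules. Let
$\tau\in\cH^\vee$ be the first Fourier coefficient of $h$. It induces a map
$M\to\varrho^\vee$. The image $J$ lies in the module $J_\alpha$ of inertia invariant forms
with eigenvalue $\alpha$. As $\cS[\fq]=Rg_\alpha$, we must show $J=J_\alpha$.

Let $k\ge1$ be the rank of $\cA[\fq]$ and let $m$ be the rank of $M'$. The submodule
$\cA\tau$ of $\cH^\vee$ is free and saturated, with quotient $\cA^\vee$. So $\cA[\fq]\tau$
is saturated of corank at most one in $\cH^\vee[\fq]=\Hom(M',\varrho^\vee)$. An element of
$\cA[\fq]$ acts as an equivariant map $\varrho\otimes M'\to\varrho\otimes M$. Hence
$\cA[\fq]\tau\subset\Hom(M',J)$. Let $\delta$ be the dimension of the image of $J$ in the
reduction of $\varrho^\vee$ modulo the maximal ideal of $R$. Then
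\[
2m-1\le k\le m\delta .
\]
In particular $\delta\geq1$, which finishes the proof if $J_\alpha$ has rank one.

Otherwise $\varrho$ is unramified at $p$ and $\varrho(\Frob_p)$ is scalar. We must exclude
$\delta=1$. In that case $k=1$, so the Artin ring $\cA_\fq$ is Gorenstein. Then $\cS_\fq$
is free and $\cH_\fq\to\cS_\fq$ splits. Let $\mathfrak a\subset\fq$ be the ideal generated
by the differences between the Hecke operators of index prime to $N_0p$ and their
eigenvalues. Then $\cH_\fq[\mathfrak a]\to\cS_\fq[\mathfrak a]$ is surjective. The source
is a sum of copies of $\varrho$ by \cite{BLR}, so $\rU_p$ is scalar on the target. But the
target contains $g(\tq)$ and $g(\tq^p)$ for an eigenform $g$ of level $N_0$, and
$\rU_pg(\tq^p)=g(\tq)$. This is a contradiction. (This use of the two oldforms is
borrowed from \cite{Wie}.)
\end{proof}

The fibre of $\varprojlim Y_r\to Y_s$ is the set of $v\in T_p\cE$ with $v\equiv N_0P$
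modulo $p^s$. Let $\cD$ be the sheaf on $Y_s$ whose stalk is the $\cO$-dual of the
continuous functions $f$ on this set satisfying $f(bv)=b^{-1}f(v)$ for $b\in\Gamma$.
Integration gives a map $\bH/\fP\to\rH^1(Y_s\otimes\Qbar,\cD(1))$.

Let $\mathcal I\subset Y_{s,C}$ be the ordinary locus on which $N_0P$ has order $p^s$ in
the \'etale quotient. It is connected, by Igusa's theorem. Let
$\mathrm{ht}:T_p\cE\to\omega\otimes\widehat{\cO}_{\mathcal I}$ be the Hodge--Tate period
map. As in \cite{AIS}, integrating $\mathrm{ht}(v)^{-1}$ gives a map
$\cD\to\omega^{-1}\otimes\widehat\cO_{\mathcal I}$, and hence a map
\[
\HT:\rH^1(Y_{s,C},\cD(1))\to\rH^0(\mathcal I,\Omega^1\otimes\omega^{-1})
=\rH^0(\mathcal I,\omega).
\]

\begin{corollary}\label{class}
There is a class $a\in\rH^1(Y_{s,\ZZ[1/N_0p]},\cD(1)\otimes\varrho^\vee)$, with
coefficients in a lattice, which is a Hecke eigenvector away from $N_0p$ and satisfies
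\[
\HT(a)=\frac{u}{N_0p^s}\,\mathrm{AL}^*g_\alpha\otimes\lambda,\qquad u\in C^\times .
\]
If $R=\cO$, then $u$ is a unit.
\end{corollary}

\begin{proof}
The monodromy at the standard cusp acts on $\cD\cong\cO[[X]]$ as $1+X$. So $\cD$ has no
geometric global sections, and $j$ defines a class $a$ by the Hochschild--Serre spectral
sequence. If $R=L$, we first multiply $j$ by a power of $p$.

Near the standard cusp $\mathrm{ht}(v)=\pm\mathrm{pr}(v)\omega_{\mathrm{can}}$, where
$\mathrm{pr}:T_p\cE\to\ZZ_p$ is the canonical quotient. Approximate $\mathrm{pr}(v)^{-1}$
by functions of $v$ modulo $p^r$. We find that $\HT$ sends the image of $(x_r)\in\bH$ to
$\pm\lim\sum_bb\langle b\rangle\rU_p^{r-s}\HT(x_r)$. By \eqref{adic}, this is
$\pm\Omega_ph(x)\,d\tq_s/\tq_s$. So the formula holds near that cusp, and therefore on
$\mathcal I$.
\end{proof}

\section{The reciprocity law for diagonal classes}
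\subsection{The diagonal class}
Suppose that $\rho_1$ and $\rho_2$ are reducible on $\rG_{\QQ_p}$. Let $w_i\in W_i$ be
eigenvectors for this group. Choose Dirichlet characters $\eta_i$ of $p$-power conductor
such that $w_i$ is unramified in $\rho_i\eta_i^{-1}$. We apply Corollary \ref{class} to
$\varrho=\rho_i^\vee\eta_i$ and $\lambda=w_i$, with $s$ large enough.

Let $N$ be a multiple of $N_0$ prime to $p$. We assume that every prime other than $p$
which ramifies in $H$ or is bad for $E$ divides $N$. Let $Y/\QQ$ be the modular curve of
full level $Np^s$, with universal basis $e_1,e_2$ of $\cE[p^s]$. Consider maps
$u_i:Y\to Y_s$, $\cE\mapsto(\cE_i,P_i)$, of the following kind. The isogeny $\cE\to\cE_i$
and the point $pP_i$ modulo $p$-power torsion are determined by the level $N$ structure,
the degree of the isogeny divides a power of $N$, and $e_i$ maps to $N_0P_i$.

The Weil pairing trivializes $\eta_i$ on $Y$. Pulling back, we obtain
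\[
a_i\in\rH^1(Y,\cD_i(1)\otimes W_i),\qquad \HT(a_i)=G_i\otimes w_i .
\]
Here $G_i$ is a classical weight one form in the automorphic representation $\Pi_i$
attached to $\rho_i$. The stalk of $\cD_i$ is dual to the homogeneous functions on
$\{v\in T_p\cE: v\equiv e_i\}$. By varying $N$ and $u_i$ we obtain all translates of $G_i$
away from $p$.

The Weil pairing $\langle v,v'\rangle$ generates $\ZZ_p(1)$ when $v\equiv e_1$ and
$v'\equiv e_2$. Integrating $\langle v,v'\rangle^{-1}$ defines a pairing
$\cD_1\times\cD_2\to\cO(-1)$. The \emph{diagonal class} is
\[
z=a_1\cup a_2\in\rH^2(Y_{\ZZ[1/Np]},W(1)).
\]
As $Y$ is affine, $z$ gives a class in $\rH^1(\QQ,\rM(Y)\otimes W)$, unramified outside
$Np$.

\begin{theorem}[The reciprocity law]\label{recip}
We have $\exp^*(\loc_pz)=\pm\,G_1G_2\otimes w_1\otimes w_2$.
\end{theorem}

\begin{proof}
Let $F/\QQ_p$ be a finite extension containing $L(\mu_{Np^s})$ over which the $W_i$ are
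trivial. By Kato's description of the dual exponential \cite[II.1.2]{Ka2}, the image of
$z$ under $\HT$ in $\rH^1(F,\rH^0(\Omega^1(\mathrm{cusps}))\otimes C\otimes W)$ is
$\log\cyc\cdot\exp^*z$. So it suffices to compute Fourier expansions at one cusp on each
geometric component of $Y$.

Each component has a cusp with $e_1=\tq^{1/p^s}\zeta_{p^s}$ and $e_2=\tq^{1/p^s}$. Let
$\mathbb A$ be the circle $|\tq_0|=|p|$ around it, where $\tq_0=\tq^{1/Np^s}$. Both $u_i$
map $\mathbb A$ to $\mathcal I$. Adjoining $C$ and the $p$-power roots of $\tq_0$ gives a
perfectoid cover with group $\mathcal G=\ZZ_p(1)\rtimes\rG_F$. Its ring of functions
$\mathcal R_\infty$ has the orthogonal basis $\tq_0^m$, $m\in\ZZ[1/p]$. By almost purity
\cite{Sch}, cohomology on $\mathbb A$ with coefficients tensored with $\widehat\cO$ is
computed by the continuous cohomology of $\mathcal G$.

Write the vectors with $\mathrm{pr}(v)=1$ as $(\tq^{1/p^n}\zeta_{p^n}^x)_n$. An element
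$g\in\mathcal G$ acts on the coordinate $x$ by an affine map with linear part $\cyc(g)$.
Put $x_1=1$ and $x_2=0$. Then $\cD_i$ is the module of measures on $x_i+p^s\ZZ_p$. The map
to $\omega^{-1}\otimes\widehat\cO$ is the total mass, and the pairing has kernel
$1/(x-y)$, both up to a fixed sign.

The transform $\mu\mapsto\int e^{t(x-x_i)}d\mu$ maps $\cD_i$ continuously to the Tate
algebra $B_i=L\langle t\rangle$. The action of $\mathcal G$ extends to $B_i$. The pairing
extends too, by the convergent formula
$\sum_k(-1)^kk!\,[t^k]\big(\mu(t)\nu(-t)\big)$.

A suitable generator of $\ZZ_p(1)$ acts on $(B_i\widehat\otimes C)\,\tq_0^m$ by
$\zeta e^{p^st}$. Here $\zeta$ is a $p$-power root of unity, equal to $1$ exactly when
$m\in\ZZ$. If $\zeta\ne1$, then $\zeta e^{p^st}-1$ is invertible with inverse bounded
independently of $m$, since $s>1/(p-1)$. If $\zeta=1$, it is $t$ times a unit. Hence
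$\rH^0(\ZZ_p(1),B_i\widehat\otimes\mathcal R_\infty)=0$, and the total mass identifies
$\rH^1(\ZZ_p(1),B_i\widehat\otimes\mathcal R_\infty)$ with the functions on
$\mathbb A_C$. By inflation and restriction, a class in
$\rH^1(\mathcal G,B_i(1)\widehat\otimes\mathcal R_\infty)$ is determined by its image
under $\HT$.

The distributions $\xi_i(g):f\mapsto\int_{x_i}^{gx_i}f(x)\,dx$ form a cocycle with values
in $B_i(1)$. Its total mass $gx_i-x_i$ represents the Kummer class $[\tq]$. Therefore
$a_i=G_i(\tq)\,\xi_i\otimes w_i$ on $\mathbb A$, up to sign.

It remains to compute $\xi_1\cup\xi_2\in\rH^2(\mathcal G,L(1))$. We use homogeneous
cochains. The function
\[
\Psi(g,g')=(gx_1-g'x_2)\log\frac{gx_1-g'x_2}{\cyc(g)}
\]
is equivariant and vanishes when $g=g'$. Integrating twice gives
\[
\int_{g_0x_1}^{g_1x_1}\!\int_{g_1x_2}^{g_2x_2}\frac{dy\,dx}{x-y}
=-d\Psi(g_0,g_1,g_2)+\log\frac{\cyc(g_1)}{\cyc(g_0)}\,(g_2x_2-g_1x_2).
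\]
Thus $\xi_1\cup\xi_2=\log\cyc\cup[\tq]$. Since $\HT[\tq]=d\tq/\tq$, the theorem follows by
comparing the coefficients of each power of $\tq_0$.
\end{proof}

\subsection{Test vectors}\label{test}
From now on we assume the hypotheses of Theorem \ref{main}. Let $\Pi_E$ be the automorphic
representation of $E$. By the theorem of Harris--Kudla \cite{HK} and our assumption on
local signs, there are holomorphic weight one forms in $\Pi_1$ and $\Pi_2$ whose product
has non-zero projection to $\Pi_E$.

Call $\phi:\rM(Y)\to T$ a \emph{parametrization} if it is a Hecke operator killing the
boundary cohomology, followed by a homomorphism from the Jacobian to $E$. It also acts on
forms of weight two. Let $\omega_E$ be a N\'eron differential.

\begin{proposition}\label{anyp}
Let $p$ be as in Theorem \ref{main}(1). For any eigenvectors $w_1,w_2$, one can choose
$s,N,u_i$ and $\phi$ so that $\kappa=\phi(z)\in\rH^1(\QQ,T\otimes W)$ has dual exponential
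equal to a non-zero multiple of $\omega_E\otimes w_1\otimes w_2$.
\end{proposition}

\begin{proof}
The representation $\Pi_{i,p}$ is a unitary principal series. We realize it on sections of
a line bundle over $\mathbf P^1(\QQ_p)$. In this model the $\rU_p$-eigenvector $g_\alpha$
is the standard section supported on $\ZZ_p$ in the big cell. So the component at $p$ of
$G_i$ is non-zero, has level $p^s$, and is supported on the ball of lines congruent to
$e_i$ modulo $p^s$. As $s$ varies, the translates of $G_1\otimes G_2$ therefore span the
sections on $\mathbf P^1\times\mathbf P^1$ supported off the diagonal.

The quotient by these sections is the normalized induction of
$(\mu|\cdot|^{1/2},\mu^{-1}|\cdot|^{-1/2})$, with $\mu$ unitary. It has no tempered
quotient. Hence the non-zero projection $\Pi_1\otimes\Pi_2\to\Pi_E$ is non-zero on
$G_1\otimes G_2$, for a suitable $s$ and suitable translates away from $p$. Now apply
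Theorem \ref{recip}.
\end{proof}

For almost all $p$ we need integral information. Fix $N_0$, $N$ and translates
$g_i\in\Pi_i$ on $Y(N)$, as above but with no level at $p$. Fix also a parametrization
with $\phi(g_1g_2)=\mathbf I\,\omega_E$ and $\mathbf I\neq0$. These data do not depend on
$p$.

For any parametrization $\phi$ of a curve $Y$, there are a map $\iota:T\to\rM(Y)$, an
integer $d\ne0$ and an integral Hecke correspondence $\rt$ such that
\begin{equation}\label{proj}
\phi\iota=d,\qquad \iota\phi=\rt\ \text{ on }\rM(Y),\qquad
\rt=0\ \text{ on }\rH^0(Y\otimes\Qbar).
\end{equation}
This follows from multiplicity one and the Jacobson density theorem. For our fixed data we
choose $\iota,d,\rt$ in Betti cohomology, independently of $p$.

We call $p$ \emph{large} if it lies outside the support of $\rt$ and satisfies the
following conditions.
\begin{enumerate}
\item[(a)] $p\ge5$, $p\nmid dN\varphi(N)[H:\QQ]$, and $\mathbf I$ is a unit at all primes
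above $p$.
\item[(b)] $\rG_{H(\mu_N)}\to\GL_2(\ZZ_p)$ is surjective.
\item[(c)] $\rH^0(\QQ_v,\bar T\otimes W)=\rH^0(\QQ_v,\End(\bar T)(1))=0$ for all
$v\mid N$.
\item[(d)] No non-zero class in $\rH^1(\QQ,\End(\bar T))$ is finite flat at $p$ and
unramified elsewhere.
\end{enumerate}
Almost all primes are large. Condition (b) is Serre's theorem \cite{Se}, and (d) follows
from \cite{Fl}; see also \cite{DFG}. For (c), use the finiteness of the local torsion of
$E$. For the second group, use purity when $E$ has potentially good reduction at $v$, and
the Tate curve otherwise.

For large $p$ we take $s=1$, $\eta_i=1$ and $R=\cO$. We replace $z$ by its trace to
$Y(N)$, and from now on $Y$ denotes $Y(N)$ in this case. Letting $w_i$ run through a basis
of $\Frob_p$-eigenvectors in $W_i$ gives four classes $\kappa=\phi(z)$.

\begin{proposition}\label{index}
Let $p$ be large. Let $\partial:\rH^1_f(\QQ_p,T\otimes W)\to\cO^4$ be given by the local
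Tate pairings with the four classes $\kappa$. Then the kernel and cokernel of $\partial$
have the same finite length.
\end{proposition}

\begin{proof}
Let $\beta_i$ be the eigenvalue of $\Frob_p$ on $w_i$, and let $\alpha_i$ be the other
eigenvalue on $W_i$. For a subgroup $x\subset\cE[p]$ of order $p$, let $g_i^x$ be the
pullback of $g_i$ along $\cE\to\cE/x$. Comparing expansions at the standard cusp, we see
that $G_i$ is a fixed unit times
\[
G_{i,x}=p^{-1}(g_i^x-\beta_ig_i),\qquad x=\langle e_i\rangle .
\]
We have $\sum_xg_i^x=p(\alpha_i+\beta_i)g_i$ and $\sum_xg_1^xg_2^x=p\rT_p(g_1g_2)$. Put
$\beta=\beta_1\beta_2=(\alpha_1\alpha_2)^{-1}$. Subtracting the terms with $x=y$ from the
full double sum gives
\[
\sum_{x\ne y}G_{1,x}G_{2,y}=\big(\beta^{-1}-p^{-1}\rT_p+p^{-1}\beta\big)g_1g_2 .
\]
By Theorem \ref{recip}, $\exp^*\kappa$ is a unit of $\cO_C$ times
$p^{-1}(p-a_p(E)\beta+\beta^2)\,\omega_E\otimes w_1\otimes w_2$.

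The Tate pairing is the pairing of $\exp^*$ with $\log$ \cite{Ka2}. The points of the
formal group give a free submodule $Z^0$ of $Z=\rH^1_f(\QQ_p,T\otimes W)$. The logarithm
maps $Z^0$ onto $p$ times the standard lattice. So $\partial|_{Z^0}$ is injective, and the
length of its cokernel is the valuation of $\prod_\beta(p-a_p(E)\beta+\beta^2)$. The four
values of $\beta$ are the eigenvalues of $\Frob_p$ on $W$, and they are permuted by
inversion. Hence this valuation is also the length of
$Z/Z^0=(E(\FF_p^{\mathrm{ac}})\otimes W)^{\Frob_p}$. The proposition follows.
\end{proof}

\section{Level raising at Taylor--Wiles primes}
\subsection{The norm relation}
Let $N'$ be the level of $Y$. We call $q$ an \emph{$n$-admissible Taylor--Wiles prime} if
it splits completely in $H(\mu_{N'p^n})$ and lies outside the support of $\rt$.

Let $Y^\sharp\to Y$ classify triples $(C_0,C_1,C_2)$ of distinct subgroups of order $q$ in
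$\cE$. Let $\pi$ be the forgetful map to $Y$, and let $\pi_i$ be the map
$\cE\mapsto\cE/C_i$. Remembering only $C_0$ gives a Galois cover $Y^\sharp\to Y_0(q)$,
whose group is the Borel subgroup of $\mathrm{PGL}_2(\FF_q)$. Let $Y_q$ be the
intermediate cover whose group is the quotient $\Delta_q=\langle\delta_q\rangle$ of
$\FF_q^\times$ of order $p^n$. Its level subgroup contains the centre at $q$. We put
\[
z_q=\mathrm{Tr}_{Y^\sharp/Y_q}(\pi_1^*a_1\cup\pi_2^*a_2).
\]
The coefficient sheaves are identified through the isogenies. For large $p$ we also take
the trace from level $Np$ to level $N$. For a finite set $Q$ of such primes, fibre
products give $Y_Q$, $\Delta_Q$ and $z_Q$.

\begin{lemma}\label{norm}
For $q\notin Q$ we have, modulo $p^n$,
\[
\pi_*z_{Qq}=0,\qquad \pi_{0*}z_{Qq}=-(\rT_q-2)^2z_Q .
\]
\end{lemma}

\begin{proof}
The primes in $Q$ play no role, so assume $Q=\emptyset$. The first relation holds because
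there are $q-1$ choices of $C_0$ for given $C_1,C_2$. Modulo $p^n$, multiplication by $q$
acts trivially on the level structure and on all coefficients. Also $\rT_qa_i=2a_i$, since
$q$ splits in $H$. The indicator function of distinct triples is
\[
1-[C_1=C_2]-[C_0=C_1]-[C_0=C_2]+2[C_0=C_1=C_2].
\]
Under $\pi_{0*}$, these five terms contribute $4\rT_qz$, $-\rT_q^2z$, $-4z$, $-4z$ and
$2(q+1)z$ respectively.
\end{proof}

Let $w$ be the Atkin--Lehner involution of $Y_0(q)$, and put $\rU=\pi_0^*\pi_*-w$. This
operator lifts to a Hecke operator on $Y_q$ commuting with $\Delta_q$. We have
\[
\rU\pi^*=q\pi_0^*,\qquad \rU\pi_0^*=\pi_0^*\rT_q-\pi^*,\qquad
\rU^2-1=\pi_0^*(\rT_q\pi_*-\pi_{0*})-\pi^*\pi_* .
\]
Suppose that $X^2-a_q(E)X+q$ has roots $\alpha,\beta$ in $\cO$. Define
\[
\iota_q=(\alpha\pi_0^*-\pi^*)\iota,\qquad \phi_q=\phi(\alpha\pi_*-\pi_{0*}),\qquad
\Theta_q=(\rU-\beta)(\rU^2-1).
\]
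Both $\iota_q$ and $\phi_q$ intertwine $\rU$ with $\alpha$. A direct computation from
\eqref{proj} gives
\begin{equation}\label{stab}
\iota_q\phi_q=\rt\,\Theta_q,\qquad \phi_q\iota_q=d(\alpha^2-1)(\alpha-\beta).
\end{equation}
By Lemma \ref{norm}, $\phi_q$ sends the trace of $z_q$ to $(a_q(E)-2)^2\kappa$ modulo
$p^n$.

\subsection{Large primes}
For large $p$, we require in addition that the eigenvalues of $\Frob_q$ on $E[p]$ lie in
$\FF_p\setminus\{\pm1\}$. Put $R_Q=\cO[\Delta_Q]$.

\begin{proposition}\label{TW}
There are free $R_Q$-modules $\cT_Q$ of rank two with an action of $\rG_\QQ$, and for each
$\kappa$ there are classes $\kappa_Q\in\rH^1(\QQ,\cT_Q\otimes W)$. They are unramified
outside $NpQ$ and have the following properties.
\begin{enumerate}
\item $\cT_\emptyset=T$, $\kappa_\emptyset=\kappa$ and $\cT_{Qq}/(\delta_q-1)=\cT_Q$. The
image of $\kappa_{Qq}$ is $(\rT_q-2)^2\kappa_Q$ modulo $p^n$, and $\rT_q-2$ acts by a unit
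of $R_Q$.
\item The determinant of $\cT_Q$ is $\cyc$, and its finite quotients are finite flat at
$p$.
\item At $q\in Q$, the module $\cT_Q$ is a sum of two residually distinct characters. A
generator $\tau_q$ of tame inertia acts by $\mathrm{diag}(\delta_q,\delta_q^{-1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
This is the construction of \cite{TW}, together with Lemma \ref{norm}. Let $e_Q$ be the
ordinary idempotent of $\rt\prod_{q\in Q}\Theta_q$. Put $\cT_Q=e_Q\rM(Y_Q)$ and
$\kappa_Q=e_Qz_Q$. Since $e_Q$ kills $\rH^0$ and the curves are affine, $e_Q\rH^1$ is an
exact functor of the coefficient $R_Q$-module. So $\cT_Q$ is free, and its coinvariants
are computed at Iwahori level.

The calculation \eqref{stab}, with $\alpha$ now a root of the Hecke polynomial in $R_Q$,
shows that $\alpha\pi_*-\pi_{0*}$ identifies $\cT_{Qq}/(\delta_q-1)$ with $\cT_Q$. This
proves (1). The central characters that occur have conductor dividing $N$ and order a
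power of $p$, so they are trivial. The curves have good reduction at $p$. This proves (2).
Part (3) is local-global compatibility \cite{Car}.
\end{proof}

\subsection{Arbitrary primes}
For general $p$ we construct only first order deformations, with bounded denominators. Let
$\kappa$ be as in Proposition \ref{anyp}. Let $\Sigma$ consist of $\infty$ and the primes
dividing $Np$.

\begin{proposition}\label{first}
Let $\gamma\in\rG_\Sigma$ fix $H(\mu_{N'p^\infty})$ and have distinct eigenvalues in
$\ZZ_p$ on $T$. Let $q_n$ be $n$-admissible Taylor--Wiles primes with Frobenius elements
$F_n\to\gamma$. For large $n$ there are classes
$c_n\in\rH^1(\rG_{\Sigma q_n},\End(T/p^n))$ with the following properties.
\begin{enumerate}
\item $c_n\cup\kappa=0$ in $\rH^2(\rG_{\Sigma q_n},T/p^n\otimes W)$.
\item $c_n(\tau_{q_n})=C_n(2F_n-\tr F_n)$, where $C_n\in\cO$ tends to a non-zero limit.
\item If cocycles representing $\loc_pc_n$ converge along a subsequence, the limit lies in
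$\rH^1_g(\QQ_p,\End V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $q=q_n$, $F=F_n$, $a=a_q(E)$, $\delta=\delta_q$ and $\rM_0=\rM(Y_0(q))/p^n$. The
module $\widetilde\rM=\rM(Y_q)/(p^n,(\delta-1)^2)$ is the cohomology of a local system on
$Y_0(q)$. It sits in an exact sequence
\[
\rH^0(Y_0(q)\otimes\Qbar,\cO/p^n(1))\to\rM_0\xrightarrow{\delta-1}\widetilde\rM\to\rM_0\to0 .
\]
The map $d\phi_q=\phi_q\rt$ kills the image of $\rH^0$. Pushing out along $d\phi_q$ and
pulling back along $\iota_q$ gives an extension $\widetilde T$ of $T/p^n$ by itself. Let
$c$ be its class, and let $\epsilon$ be its canonical nilpotent endomorphism. Then
$\delta=1+D\epsilon$ on $\widetilde T$, where $D=d\phi_q\iota_q$.

By \eqref{stab}, the class $\rt\Theta_qz_q$ with coefficients in $\widetilde\rM\otimes W$
lifts $(a-2)^2\iota_q\kappa$. Hence $(a-2)^2c\cup\kappa=0$. Put
$c_n=(a-2)^2(\alpha-\beta)^2c$. This satisfies (1).

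Consider the cuspidal part of $\rM(Y_q)$. The local components at $q$ have trivial central
character, and their vectors of this level embed in the Jacquet module. So \cite{Car}
gives, for a suitable lift $F$ of Frobenius, a suitable $\tau=\tau_q$ and all $j$,
\begin{equation}\label{CH}
(F\tau^j-\rU\delta^j)(\rU\delta^jF\tau^j-q)=0 .
\end{equation}
Choose a prime $r\equiv1\pmod q$ with the same Frobenius as $q$ in
$\QQ(\mu_{N'},E[p^n])$. The operator $\rT_r-r-1$ maps $\rM(Y_q)$ into its cuspidal part,
and it acts on $T/p^n$ as $a-2$. So \eqref{CH} holds on $\widetilde T$ after
multiplication by this operator.

Write $\tau=1+\epsilon X$ on $\widetilde T$. Then $X$ commutes with $F$. Subtracting the
cases $j=0$ and $j=1$ of \eqref{CH} gives
\[
(a-2)\big(X(2F-a)-D(\alpha-\beta)\big)=0 .
\]
Since $(2F-a)^2=(\alpha-\beta)^2$, we get (2) with $C_n=(a-2)^2(\alpha-\beta)D$. The limit
is non-zero because the eigenvalues of $\gamma$ are distinct and have product $1$.

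The level at $p$ is fixed, so only finitely many inertial types occur there. By \cite{Car}
and Grothendieck's criterion, all the $\rM(Y_q)\otimes L$ are semistable over one finite
extension of $\QQ_p$, with Hodge--Tate weights in $\{0,1\}$. The extension defined by
$c_n$ is a subquotient of a lattice in a sum of such representations. By Liu's theorem
\cite{Liu}, a $p$-adic representation all of whose finite quotients have this property is
semistable over that extension. This proves (3).
\end{proof}

\section{Bounding locally trivial classes}
We treat two cases together.
\begin{enumerate}
\item[(I)] The prime $p$ and the class $\kappa$ are as in Proposition \ref{anyp}. We put
$A=M=L$, $\cT=V$ and $Q=\emptyset$.
\item[(II)] The prime $p$ is large, $A$ is a non-zero quotient of $R_Q/p^n$, $M=A^\vee$ and
$\cT=\cT_Q\otimes A$. We write $\kappa$ for the image of one of the classes $\kappa_Q$.
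\end{enumerate}
Let $\Sigma$ consist of $\infty$ and the primes dividing $NpQ$. Decompose $W$ (or
$W\otimes L$ in case (I)) into absolutely irreducible summands. Let $W_0$ be one of them,
and let $\kappa_0$ be the corresponding component of $\kappa$.

Let $H'$ be the extension of $H(\mu_{N'p^\infty})$ cut out by $\cT$. By \cite{Se} and
condition (b), $\Gal(H'/\QQ)$ has a central element which fixes $H$ and acts on $\cT$ by a
scalar $u$ with $u-1$ invertible. In case (II) we take $u=-1$. By Sah's lemma, restriction
to $\rG_{H'}$ is injective on $\rH^1(\QQ,\cT\otimes W_0\otimes M)$, and likewise for
$W_0^\vee$.

For $\sigma\in\rH^1(\QQ,\cT\otimes W_0^\vee\otimes M)$, let $M_\sigma\subset M$ be the
submodule generated by the coordinates of the elements $\sigma(h)$, $h\in\rG_{H'}$. Then
the annihilator of $M_\sigma$ kills $\sigma$.

\begin{theorem}\label{strict}
Suppose that $\sigma\in\rH^1(\rG_\Sigma,\cT\otimes W_0^\vee\otimes M)$ is locally trivial
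at every place of $\Sigma$. Then for every $x\in M_\sigma$ we have
\[
x\cdot\loc_p\kappa_0=0\quad\text{in }\rH^1(\QQ_p,\cT\otimes W_0\otimes M).
\]
\end{theorem}

\begin{proof}
Put $\fg=\End_A\cT$ and $\fg^*=\Hom_A(\fg,M)(1)$. We pair $y\in\cT\otimes W_0$ with
$y'\in\cT\otimes W_0^\vee\otimes M$ to get the element
$y\cdot y'\in\fg^*$ given by $X\mapsto\langle Xy,y'\rangle$.

\emph{Step 1: a primitive of $\kappa_0\cup\sigma$.}
Define local conditions $\mathcal L_v\subset\rH^1(\QQ_v,\fg)$. For $v\mid N$ we allow all
classes, and for $v\in Q$ the unramified classes. At $p$ we take $\rH^1_g$ in case (I) and
the finite flat classes in case (II).

The Selmer group $\rH^1_{\mathcal L}(\rG_\Sigma,\fg)$ is zero. In case (I) this is the
vanishing of the adjoint Selmer group of a non-CM elliptic curve, valid for every $p$
\cite[Theorem B]{NT}, together with class field theory for the scalars. In case (II), a
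non-zero class may be assumed to be killed by the maximal ideal. It then comes from
$\fg\otimes\mathrm{soc}(A)$. Its components in $\rH^1(\QQ,\End\bar T)$ are finite flat at
$p$. They are unramified at $Q$ by Proposition \ref{TW}(3), and at $N$ by (c). So they
vanish by (d).

Write $\sigma=dm_v$ on $\rG_{\QQ_v}$ for $v\in\Sigma$. These trivializations make
$\kappa_0\cup\sigma$ a class in $\rH^2_c(\rG_\Sigma,\fg^*)$. By Poitou--Tate duality and
the vanishing just shown, $\bigoplus_v\mathcal L_v^\perp$ surjects onto this group.
Therefore there is a continuous cochain $\theta$ on $\rG_\Sigma$ such that
\[
d\theta=\kappa_0\cup\sigma,\qquad
\theta_v:=\theta+\kappa_0\cup m_v\ \text{ has class in }\mathcal L_v^\perp
\quad(v\in\Sigma).
\]

\emph{Step 2: global reciprocity.}
Let $\gamma\in\rG_\Sigma$ fix $H(\mu_{N'p^\infty})$. In case (I), assume that it has
distinct eigenvalues in $\ZZ_p$ on $T$. In case (II), assume that its eigenvalues on
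$E[p]$ lie in $\FF_p\setminus\{\pm1\}$. Such elements exist by \cite{Se} and (b). Put
$X_\gamma=2\gamma-\tr\gamma\in\fg$ and $m_\gamma=(\gamma-1)^{-1}\sigma(\gamma)$. We claim
that
\begin{equation}\label{key}
\big(\theta(\gamma)+\kappa_0(\gamma)\cdot\gamma m_\gamma\big)(X_\gamma)=0 .
\end{equation}

In case (II), choose an $n$-admissible Taylor--Wiles prime $q$ whose Frobenius agrees with
$\gamma$ on all the finite data above. The module $\cT_{Qq}\otimes A[\epsilon]$, with
$\delta_q=1+\epsilon$, defines a class $c\in\rH^1(\rG_{\Sigma q},\fg)$. By Proposition
\ref{TW}, $c$ satisfies the conditions $\mathcal L_v$, the element $c(\tau_q)$ is a unit
multiple of $X_\gamma$, and $c\cup\kappa_0=d\kappa'$ for some cochain $\kappa'$. Then
\[
\kappa'\cup\sigma+c\cup\theta
\]
is a $2$-cocycle with values in $M(1)$. At any place where $\sigma=dm_v$, it differs from
$c\cup\theta_v$ by the coboundary of $\kappa'\cup m_v$. This applies also at $q$, with
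$m_q=m_\gamma$. The local invariants at $\Sigma$ vanish by Step 1. At $q$ the cocycle
$\theta_q$ is unramified, and the invariant is $\theta_q(\Frob_q)(c(\tau_q))$ up to a
unit. The sum of the invariants is zero, which gives \eqref{key}.

In case (I), multiply $\sigma,\theta$ and the $m_v$ by a power of $p$ to make them
integral. Apply the same calculation modulo $p^n$ to the classes $c_n$ of Proposition
\ref{first}. Pass to a subsequence along which the cocycles $c_n$ converge on each
$\rG_{\QQ_v}$, $v\in\Sigma$. The limits lie in $\mathcal L_v$, so the invariants at the
finite places of $\Sigma$ tend to zero. The invariant at $\infty$ is killed by $2$. Hence
the invariant at $q_n$ tends to zero. Proposition \ref{first}(2) now gives \eqref{key}.

\emph{Step 3: commutators.}
For $g,h\in\rG_{H'}$ we have
$\theta(gh)=\theta(g)+\theta(h)-\kappa_0(g)\cdot\sigma(h)$. Replacing $\gamma$ by
$[g,h]\gamma$ does not change $X_\gamma$, $\kappa_0(\gamma)$ or $\sigma(\gamma)$. It
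changes $\theta(\gamma)$ by $\kappa_0(h)\cdot\sigma(g)-\kappa_0(g)\cdot\sigma(h)$. The
conjugates of $X_\gamma$ span the endomorphisms of trace zero. So \eqref{key} implies
\begin{equation}\label{sym}
\mu(\kappa_0(g),\sigma(h))=\mu(\kappa_0(h),\sigma(g)),
\end{equation}
where $\mu$ is the natural pairing with values in $\mathrm{Sym}^2\cT\otimes M$.

Extend $\kappa_0$ and $\sigma$ to $A[\rG_\QQ]$-linear maps on
$\mathcal U=A\otimes\rG_{H'}^{\mathrm{ab}}$. The algebra $A[\rG_\QQ]$ surjects onto
$\End_A(\cT\otimes W_0)$, because the reduction of $\cT\otimes W_0$ modulo the maximal
ideal of $A$ is absolutely irreducible. Let $g\in\ker\sigma\subset\mathcal U$. By
\eqref{sym}, $\mu(y,\sigma(h))=0$ for all $h$ and all $y$ in the
$\End_A(\cT\otimes W_0)$-span of $\kappa_0(g)$. Taking for $y$ a coordinate of
$\kappa_0(g)$ times a basis vector, we see that every coordinate of $\kappa_0(g)$ kills
$M_\sigma$.

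Thus, for $x\in M_\sigma$, the map $x\kappa_0$ factors through
$\sigma(\mathcal U)=\cT\otimes W_0^\vee\otimes M_\sigma$. The resulting equivariant map to
$\cT\otimes W_0\otimes M$ is the identity of $\cT$ tensored with a $\Gal(H/\QQ)$-map. It
extends to a map $\psi$ on $\cT\otimes W_0^\vee\otimes M$, because $M$ is injective over
$A$ and $[H:\QQ]$ is invertible in $A$. By the injectivity of restriction,
$x\kappa_0=\psi_*\sigma$ as global classes. Localizing at $p$ proves the theorem.
\end{proof}

\section{Applications to the Birch and Swinnerton-Dyer conjecture}
\subsection{Proof of Theorem \ref{main}(1)}
We have $\rH^1(\QQ_v,V\otimes W)=0$ for $v\ne p$. At $p$, the dual exponential identifies
$\rH^1/\rH^1_f$ with a space of dimension four. By Proposition \ref{anyp}, this space is
spanned by four classes $\kappa$. Global reciprocity shows that every class in
$\rH^1_f(\QQ,V\otimes W)$ is locally trivial at $p$.

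Let $\sigma$ be the component of such a class in $V\otimes W_0^\vee$. One of the four
classes has $\loc_p\kappa_0\neq0$. Theorem \ref{strict} gives $M_\sigma=0$, so $\sigma=0$.
The vanishing of $\rH^1_f$ at all coefficient primes above $p$ implies that
$\Sel_{p^\infty}(E/H)^\rho$ and $\Sha(E/H)^\rho[p^\infty]$ are finite. \qed

\subsection{Proof of Theorem \ref{main}(2)}
Let $p$ be large. For an $R_Q/p^n$-module $M$ of finite length, let $\Sel(M)$ be the group
of classes in $\rH^1(\rG_\Sigma,\cT_Q\otimes W\otimes M)$ that are finite flat at $p$. The
local cohomology vanishes at all other places of $\Sigma$. It suffices to prove
$\Sel(\FF)=0$.

We use the following standard properties of flat cohomology \cite[III.1]{Mi}. For an
unramified character $\psi$, the functor
$M\mapsto\rH^1_{\mathrm{fl}}(\ZZ_p,\cT_Q\otimes\psi\otimes M)$ is right exact. The flat
conditions are exact annihilators of each other under local duality. Finally,
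\begin{equation}\label{len}
\mathrm{length}\,\rH^1_{\mathrm{fl}}(\ZZ_p,\cT_Q\otimes\psi\otimes M)
=\mathrm{length}\,M+\mathrm{length}\,\rH^0(\QQ_p,\cT_Q\otimes\psi\otimes M).
\end{equation}
It follows that $\Sel$ is left exact. The Greenberg--Wiles formula gives
\begin{equation}\label{GW}
\mathrm{length}\,\Sel(M)=\mathrm{length}\,\Sel(M^\vee).
\end{equation}

Suppose first that $\rH^0(\QQ_p,\bar T\otimes W)=0$. Then the map $\partial$ of
Proposition \ref{index} is an isomorphism. So the four classes span
$\rH^1/\rH^1_{\mathrm{fl}}$ modulo $\varpi$. The argument of the previous subsection, with
$A=\FF$ and $Q=\emptyset$, gives $\Sel(\FF)=0$.

We cannot rule out infinitely many $p$ with $\rH^0(\QQ_p,\bar T\otimes W)\ne0$. For these
primes $\partial$ is not surjective, and we remove its cokernel by deforming in two
directions. In this case $E$ is ordinary at $p$ and $\bar T$ splits on $\rG_{\QQ_p}$.
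Exactly one character $\psi$ in $W|_{\rG_{\QQ_p}}$ has
$\rH^0(\QQ_p,\bar T\otimes\psi)\neq0$. Let $j$ be its multiplicity, and write
$\rH^1_f(\QQ_p,T\otimes\psi)\cong\cO\oplus\cO/\varpi^m$. By Proposition \ref{index}, the
cokernel of $\partial$ has length $jm$. Fix $k\geq jm+4$ and $n\ge k$.

\emph{Step 1: the choice of $Q$.}
Consider the classes in $\rH^1(\QQ,\ad^0\bar T(1))$ that are unramified outside $Np$ and
trivial at the primes dividing $N$. By the Greenberg--Wiles formula and (c), they form a
space of dimension at least $1+\dim\rH^0(\QQ_p,\ad^0\bar T)=2$. Fix a plane in this space.
By (b) and Sah's lemma, a non-zero class remains non-zero over $H(\mu_{Np^n},E[p])$. The
usual Chebotarev argument gives a set $Q=\{q_1,q_2\}$ of $n$-admissible Taylor--Wiles
primes such that $\loc_Q$ is injective on the plane.

A non-zero tangent vector of $R_Q/\varpi$ gives a class $c\in\rH^1(\QQ,\ad^0\bar T)$ that
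is ramified at $Q$. It pairs non-trivially at $Q$ with some class in the plane. Global
reciprocity gives $\loc_pc\neq0$. Let $\cT_c$ be the corresponding deformation over
$\FF[\epsilon]$. The invariant vector of $\bar T\otimes\psi$ does not lift to an invariant
vector of $\cT_c\otimes\psi$. Indeed, a lift would split the connected-\'etale sequence.
As the determinant is fixed, it would then trivialize $\loc_pc$.

\emph{Step 2: the local module.}
Let $R=\cO[[\epsilon_1,\epsilon_2]]/\fm^k$, where $\fm$ is the maximal ideal. This is a
quotient of $R_Q/p^n$, with $\delta_{q_i}=1+\epsilon_i$. Put $A_i=R/(\varpi,\fm^i)$ and
$Z_{\psi'}=\rH^1_{\mathrm{fl}}(\ZZ_p,\cT_Q\otimes\psi'\otimes R)$ for each character
$\psi'$ in $W|_{\rG_{\QQ_p}}$.

By \eqref{len}, $Z_{\psi'}\cong R$ for $\psi'\ne\psi$, and $Z_\psi$ has two generators. By
\eqref{len} and Step 1, $Z_\psi\otimes A_2$ has length $5$, and $Z_\psi\otimes\FF[\epsilon]$
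has length $3$ for every non-zero tangent vector. So the generators of $Z_\psi\otimes A_2$
satisfy one linear relation, which vanishes in no tangent direction. Lifting it gives a
relation $(x,y)$ in $Z_\psi$ such that $\varpi,x,y$ generate $\fm$. We obtain a surjection
\[
Z'=R^{4-j}\oplus\big(R^2/R\cdot(x,y)\big)^j\longrightarrow
Z=\rH^1_{\mathrm{fl}}(\ZZ_p,\cT_Q\otimes W\otimes R).
\]
We choose it compatibly with the decomposition of $W$ into irreducible summands.

Define $\partial^0:Z'\to R^4$ to be the identity on the free summands and
$(m_1,m_2)\mapsto ym_1-xm_2$ on the others. Let $\partial_Q:Z'\to R^4$ be given by pairing
with the four classes $\kappa_Q$. Since $x,y$ is a regular sequence in
$\cO[[\epsilon_1,\epsilon_2]]$, every solution of $xu_1+yu_2=0$ in $R$ is a multiple of
$(y,-x)$ modulo $\fm^{k-1}$. Hence
\begin{equation}\label{U}
\partial_Q\equiv U\partial^0\pmod{\fm^{k-1}}
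\end{equation}
for a matrix $U\in\mathrm{Mat}_4(R)$.

We claim that $U$ is invertible. Specialize to $\cO/\varpi^{k-1}$ by $\epsilon_i\mapsto0$.
Then $\partial_Q$ becomes a unit times $\partial$, so its cokernel has Fitting ideal
$(\varpi^{jm})\neq0$. On the other hand $Z_\psi\otimes\cO/\varpi^m$ is free of rank two, so
$\varpi^m$ divides the images of $x$ and $y$. By \eqref{U}, the Fitting ideal is contained
in $(\det U\cdot\varpi^{jm})$. This proves the claim.

\emph{Step 3: conclusion.}
Let $\sigma\in\Sel(A_2^\vee)$, and lift $\loc_p\sigma$ to $Z'\otimes A_2^\vee$. By global
reciprocity and \eqref{U}, the lift is killed by $\partial^0$. So its free components
vanish, and each other component satisfies $ym_1=xm_2$. The Koszul complex of $x,y$ on the
injective hull of $\FF$ over $\FF[[x,y]]$ is exact in the middle. Hence
$(m_1,m_2)=(xm',ym')$ for some $m'\in A_3^\vee$. Thus $\sigma$ is locally trivial when
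viewed in $\Sel(A_3^\vee)$.

Apply Theorem \ref{strict} with $A=A_3$ to each component $\sigma_0$ of $\sigma$. For
$\xi\in M_{\sigma_0}$, we get $\xi\cdot\loc_p\kappa_0=0$ for all four classes. Pair this
with the summand $Z'_0$ of $Z'$ belonging to $W_0^\vee$. By \eqref{U}, $\xi$ is killed by
all coordinates of $\partial^0(Z_0')$. The ideal they generate contains $(x,y)$. So $\fm$
kills $M_{\sigma_0}$, and therefore $\fm\sigma=0$.

By left exactness, $\Sel(A_2^\vee)=\Sel(\FF)$. But the socle of $A_2$ is $\FF^2$. So
\eqref{GW} gives
\[
2\dim\Sel(\FF)\le\dim\Sel(A_2)=\dim\Sel(A_2^\vee)=\dim\Sel(\FF).
\]
Hence $\Sel(\FF)=0$. \qed

\subsection{Real quadratic fields}
A ring class character of $K$ is either totally even or totally odd. To apply Theorem
\ref{main} we need an auxiliary character of each kind.

\begin{lemma}\label{aux}
Suppose that every prime of bad reduction of $E$ splits in $K$. Let $p$ be a prime that
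does not split in $K$, and let $\xi$ be a character of $K_p^\times/\QQ_p^\times$. There is
a ring class character $\chi'$ of either prescribed signature such that $\chi'_p=\xi$ and
$L(E/K,\chi',1)\neq0$.
\end{lemma}

\begin{proof}
Embed $K$ in $\mathrm{Mat}_2(\QQ)$. The unramified representation $\Pi_{E,p}$ contains
$\xi^{-1}$. So we can choose a non-zero class $\omega$ in the $\Pi_E$-part of the Betti
cohomology of the modular tower, on which $K_p^\times$ acts by $\xi^{-1}$ and
$\pi_0(\GL_2(\mathbf R))$ acts by the prescribed sign. It suffices to find a translate of
$\omega$ away from $p$ with non-zero integral over a closed geodesic of $K$. Fourier
analysis on a ring class group then gives a non-zero toric period, and Waldspurger's
theorem \cite{Wa} gives the non-vanishing of the $L$-value.

After a translation away from $p$, we may assume that $\omega$ is non-zero on the identity
component $X(M)$, where $p\mid M$ and $M\ge3$. Choose $\gamma\in K\cap\Gamma(M)$ with
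trace greater than $2$. Write $(a_n,c_n)$ for the first column of $\gamma^n$, and arrange
that $c_1>0$. Let $\ell\equiv1\pmod{Mc_1}$ be a prime that splits in $K$, and let
$\lambda\in\ZZ_\ell^\times$ be an eigenvalue of $\gamma$. Consider the integers $n>0$ with
$\gamma^n\equiv\gamma\pmod{Mc_1}$. The closure of the corresponding powers $\lambda^n$
contains a coset $\lambda+\ell^{k_0}\ZZ_\ell$.

Let $k>k_0$ and $c=c_1\ell^k$. Let $a$ be any integer with $a\equiv a_1\pmod{Mc_1}$ and
$a\equiv\lambda\pmod{\ell^{k_0}}$. Choose $n$ as above with
$\lambda^n\equiv a\pmod{\ell^k}$, and put $d=\tr\gamma^n-a$. There is then a matrix
$\delta\in\Gamma(M)$ with first column $(a,c)$ and lower right entry $d$. It satisfies
\[
\delta=g\gamma^ng^{-1},\qquad
g=\begin{pmatrix}1&(a-a_n)/c_n\\0&c/c_n\end{pmatrix}.
\]
The matrix $g$ has positive determinant and is congruent to $1$ modulo $M\ZZ_p$. So it is
enough to show that $\omega(\delta)\ne0$ for some such $\delta$.

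Represent $\omega$ by $d\Phi$, where
$\Phi(x+iy)=\sum_{j\ne0}b_je^{2\pi(ijx-|j|y)/M}$ and $b_j\ll|j|^{-1/2+\varepsilon}$. Fix
$j_0$ with $b_{j_0}\neq0$. For any $y>0$,
\[
\omega(\delta)=\Phi(a/c+iy)-\Phi\big(-d/c+i/(c^2y)\big).
\]
Take $y=c^{-7/4}$, multiply by $e^{-2\pi ij_0a/Mc}$, and average over the allowed $a$
modulo $Mc$. In the first term only the indices $j\equiv j_0\pmod{\ell^{k-k_0}}$ survive,
and the average is $b_{j_0}+O(c^{-1/8+\varepsilon})$. In the second term, $d$ is fixed
modulo $Mc_1$ and $ad\equiv1\pmod{\ell^k}$. The bound for Kloosterman sums modulo $\ell^k$
shows that its average is $O(c^{1/8-1/2+\varepsilon})$. For large $k$, some
$\omega(\delta)$ is therefore non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
Choose $\chi'$ by Lemma \ref{aux}, with signature opposite to that of $\chi$. Write $\psi^*$
for the conjugate of a character $\psi$ of $\rG_K$. By Tate's theorem on lifting
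projective representations, there is a character $\psi_2$ of finite order with
$\psi_2/\psi_2^*=\chi/\chi'$. Put $\psi_1=\chi/\psi_2$, so that
$\psi_1/\psi_1^*=\chi\chi'$.

Both ratios are totally odd. Hence the representations $\rho_i=\mathrm{Ind}\,\psi_i$ are
odd and irreducible. Their determinants are inverse to each other, and
\[
\rho_1\otimes\rho_2=\mathrm{Ind}\,\chi\oplus\mathrm{Ind}\,\chi' .
\]
The $\rho_i$ are locally reducible at every prime that splits in $K$. So Assumption
\ref{ass} holds, and $L(E,\rho,1)\ne0$. Theorem \ref{main} now gives the vanishing of the
$p$-Selmer group for almost all $p$, the finiteness of $E(H_c)^\chi$, and the assertion
for split $p$. Here we pass between $H_c$ and a larger field $H$ by restriction and
corestriction.

Finally, suppose that $p$ does not split and $p\nmid c$. Then $\chi_p^2=1$. Choose $\chi'$
again, now with $\chi_p'=\chi_p$. Both ratios $\psi_i/\psi_i^*$ are then trivial at $p$. So
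the $\rho_i$ are reducible on $\rG_{\QQ_p}$, and Theorem \ref{main}(1) applies.
\end{proof}

\end{document}
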